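\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{dfn}[thrm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\om}{\omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Boundary Harnack principle for the normalized $p$-Laplacian]{The boundary Harnack principle for the normalized $p$-Laplacian evolution in time-varying Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{center}
\textbf{Abstract}
\end{center}

\medskip

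We prove the boundary Harnack principle for the evolution equation \eqref{p} below, for all $1<p<\infty$, in parabolic Lipschitz domains with arbitrary Lipschitz constant. Two positive solutions which vanish on a portion of the lateral boundary decay at the same rate, and their quotient is H\"older continuous up to the boundary. We also obtain two-sided gradient bounds and a backward Harnack inequality near the boundary. The proof compares every solution with one special solution, whose gradient is shown not to degenerate by means of a Liouville theorem.

\medskip

\section{Introduction}

For $n\ge 2$ and $1<p<\infty$ we consider the equation
\begin{equation}\label{p}
|Du|^{p-2}u_t=\operatorname{div}(|Du|^{p-2}Du),
\end{equation}
understood in the normalized form
\begin{equation}\label{np}
u_t=\Big(\delta_{ij}+(p-2)\frac{u_iu_j}{|Du|^2}\Big)u_{ij}.
\end{equation}
It is the heat equation when $p=2$, its stationary solutions are the $p$-harmonic functions, and it governs time-dependent tug-of-war games with noise \cite{MPR}. Its interior regularity has been studied in depth, see \cite{JS}, \cite{LY} and the references therein. Our concern is the way solutions vanish on the boundary of a domain
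\begin{equation}\label{D}
D=\{(x',x_n,t)\in\R^{n-1}\times\R\times\R \mid x_n>f(x',t)\},
\end{equation}
where, for some $L\ge1$ which is not assumed to be small,
\begin{equation}\label{lip}
|f(x',t)-f(y',s)|\le L\big(|x'-y'|+|t-s|^{1/2}\big).
\end{equation}
This class is invariant under parabolic dilations, and it includes the local models of all Lipschitz cylinders. We show that if two positive solutions $u,v$ vanish on a portion of $\p D$, then in a smaller region
\[
c\,\frac{u(A^-)}{v(A^+)}\le\frac uv\le C\,\frac{u(A^+)}{v(A^-)},
\]
where $A^-$ and $A^+$ are interior points at an earlier and at a later time. Moreover, $u/v$ is H\"older continuous up to $\p D$. The precise statement is Theorem \ref{T:main}.

For linear parabolic equations this principle goes back to \cite{K}, \cite{S}, \cite{FGS1}, \cite{FGS2} and \cite{FSY}, and a short proof is given in \cite{DS}. For $p$-harmonic functions it was proved in $C^{1,1}$ domains in \cite{AKSZ}. The Lipschitz case, with the H\"older continuity of quotients, is due to Lewis and Nystr\"om \cite{LN1}, \cite{LN2}, and Hara \cite{H} has recently established the comparison of $p$-harmonic functions in uniform domains. For nonlinear evolutions in non-divergence form, Banerjee and Garofalo \cite{BG2} proved comparison theorems in $C^{1,1}$ cylinders. The boundary estimates in \cite{AGS} and \cite{AKN} concern the different equation $u_t=\operatorname{div}(|Du|^{p-2}Du)$. To our knowledge, for \eqref{p} with $p\ne2$ the problem has remained open even in Lipschitz cylinders.

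There are two obstacles. First, uniform parabolicity is not enough: positive solutions of two different equations with constant coefficients generally vanish to different orders at a corner. One must therefore study the difference of two solutions. In non-divergence form this difference satisfies a linear equation with a drift of size $|D^2v|/|Dv|$, which is singular on the critical set. Second, the divergence structure, which is what one uses for $p$-harmonic functions, is lost on subtraction. It leaves the term $(|Du|^{p-2}-|Dv|^{p-2})v_t$, which has no sign.

Banerjee and Garofalo \cite{BG1} observed that \eqref{np} is uniformly parabolic, obeys the comparison principle, and is invariant under parabolic dilations and under $u\to ku+c$. From these symmetries they singled out a special solution $G_p$, and they controlled general solutions by comparison with its multiples. Our proof also uses a special solution. The domain \eqref{D} has no dilation symmetry, but it is mapped into itself by a parabolic cone of translations, and this singles out a solution $G$ which increases along that cone. The other symmetries allow us to treat every level set of $G$, at every scale, as a new boundary of the same kind. This is what rules out critical points of $G$.

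Section \ref{S:def} contains the definitions and the known results that we use. In Section \ref{S:car} we derive the standard decay and Carleson estimates. In Section \ref{S:liou} we prove the main new ingredient, Theorem \ref{T:liou}: an entire solution which is monotone along a parabolic cone is affine. In Section \ref{S:G} we construct $G$ and deduce that $|DG|$ is comparable to $G$ divided by the distance to $\p D$. In Section \ref{S:bhp} we build barriers from powers of $G$ with variable exponents, and prove Theorem \ref{T:main}. Section \ref{S:app} gives the gradient bounds, the backward Harnack inequality, and a global result in Lipschitz cylinders.

Finally, we record some debts. The importance of a two-sided gradient bound, and the use of monotone special solutions to obtain it, were recognized in \cite{LN1}, \cite{LN2}. Cones of monotonicity are central in \cite{C} and \cite{ACS}, and the proof of Theorem \ref{T:liou} is related in spirit to the sliding method of \cite{BCN}. We use no result from these five papers. In particular, the stationary case of Theorem \ref{T:main} gives a non-variational proof of the boundary Harnack principle of Lewis and Nystr\"om.

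\section{Preliminaries}\label{S:def}

We write $z=(x,t)$, $\|z\|=|x|+|t|^{1/2}$, and $z+y=(x+y,t)$ for $y\in\Rn$. We set
\[
Q_r(z_0)=\{|x-x_0|<r,\ |t-t_0|<r^2\},
\]
and omit the center when it is the origin. A constant is \emph{universal} if it depends only on $n,p,L$. Unless otherwise stated, $c$ and $C$ are positive universal constants.

\subsection{Viscosity solutions}

For $q\ne0$ let $a(q)=I+(p-2)|q|^{-2}q\otimes q$ and $\A(q)=\{a(q)\}$. Let also $\A(0)=\{I+(p-2)\xi\otimes\xi\mid|\xi|\le1\}$. All these matrices have eigenvalues between $\min\{1,p-1\}$ and $\max\{1,p-1\}$. We denote by $\mathcal P^\pm$ the Pucci operators with these ellipticity constants.

\begin{dfn}\label{D:sol}
A continuous function $u$ is a \emph{subsolution} of \eqref{p} if, whenever $\phi\in C^2$ and $u-\phi$ has a local maximum at $z$, we have $\phi_t(z)\le\tr(aD^2\phi(z))$ for some $a\in\A(D\phi(z))$. It is a \emph{supersolution} if $-u$ is a subsolution, and a \emph{solution} if it is both.
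\end{dfn}

This is the definition in \cite{BG1}. By Proposition 2.8 there, it is equivalent to the usual one, in which $|\xi|=1$. It also makes sense for $n=1$, when the equation is $u_t=(p-1)u_{xx}$. A solution which is constant in one space direction is a solution in the remaining variables. The class of solutions is invariant under translations, rotations, parabolic dilations, and the maps $u\to ku+c$ with $k,c\in\R$.

We will need the inequality
\begin{equation}\label{lipa}
|m|\,|\xi|\,|a-a(\xi)|\le C|q-m\xi|\qquad\text{for }a\in\A(q),\ \xi\ne0,\ m\in\R.
\end{equation}
If $|q-m\xi|\ge|m\xi|/2$, it follows from the boundedness of the matrices. Otherwise, it holds because $a(\cdot)$ is even, homogeneous of degree zero, and smooth away from the origin.

We use the following known facts.

\smallskip

\noindent(I) \emph{Harnack inequality} (\cite{KS}, \cite{W}, \cite{KST}). Let $w$ be continuous and satisfy
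\begin{equation}\label{pucci}
\mathcal P^-(D^2w)-B|Dw|\le w_t\le\mathcal P^+(D^2w)+B|Dw|
\end{equation}
in $Q_{2r}$ in the viscosity sense. Then
\begin{equation}\label{holder}
|w(z)-w(z')|\le C\Big(\frac{\|z-z'\|}{r}\Big)^{\beta_0}\sup_{Q_{2r}}|w|,\qquad z,z'\in Q_r,
\end{equation}
where $C$ and $\beta_0\in(0,1)$ depend on $n$, $p$ and a bound for $Br$. If $w\ge0$, then $w(z_1)\le Cw(z_2)$ for $z_1,z_2\in Q_r$ with $t_2-t_1\ge\eta r^2$, where $C$ depends also on $\eta>0$. Solutions of \eqref{p} satisfy \eqref{pucci} with $B=0$.

\smallskip

\noindent(II) \emph{Gradient estimates} (\cite{JS}). There is $\alpha_0=\alpha_0(n,p)\in(0,1)$ such that a solution in $Q_{2r}$ satisfies, for $z,z',(x,t),(x,s)\in Q_r$,
\[
r|Du(z)|+r^{1+\alpha_0}\frac{|Du(z)-Du(z')|}{\|z-z'\|^{\alpha_0}}+r^{1+\alpha_0}\frac{|u(x,t)-u(x,s)|}{|t-s|^{(1+\alpha_0)/2}}\le C\osc_{Q_{2r}}u .
\]
Hence a locally bounded sequence of solutions has a subsequence which converges locally uniformly, together with the gradients, to a solution. Where $Du\ne0$, the function $u$ solves a linear equation with the H\"older continuous coefficients $a(Du)$, and it is $C^\infty$ by Schauder theory.

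\smallskip

\noindent(III) \emph{Comparison and solvability} (\cite{BBP}; see also \cite{BG1}, \cite{BG3}). Let $\mathcal O\subset\{t<T\}$ be bounded and open, and let $\p'\mathcal O=\p\mathcal O\cap\{t<T\}$. If a subsolution $u$ and a supersolution $v$ in $\mathcal O$ are continuous up to $\p'\mathcal O$ and $u\le v$ there, then $u\le v$ in $\mathcal O$. Suppose that at each $z_1\in\p'\mathcal O$ the complement of $\mathcal O$ contains a \emph{tusk}
\[
\{(x_1+\sqrt s\,y,\ t_1-s)\mid 0<s<s_0,\ y\in B_*\},
\]
where $s_0>0$ and $B_*$ is a ball. Then for each $\phi\in C(\p\mathcal O)$ there is a solution in $\mathcal O$ which takes the values $\phi$ continuously on $\p'\mathcal O$.

\smallskip

\noindent(IV) \emph{The explicit solution} (\cite[Proposition 4.1]{BG1}). The function
\[
G_p(x,t)=t^{-\frac{n+p-2}{2(p-1)}}\exp\Big(-\frac{|x|^2}{4(p-1)t}\Big)
\]
is a solution in $\Rn\times(0,\infty)$.

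\subsection{The domain}

Let $d(z)=x_n-f(x',t)$ be the height of $z$ above $\p D$, and let $[x',h,t]=(x',f(x',t)+h,t)$. The \emph{foot} of $[x',h,t]$ is the point $[x',0,t]$. By \eqref{lip},
\begin{equation}\label{dlip}
|d(z)-d(z')|\le2L\|z-z'\|.
\end{equation}
We fix $\kappa=1/(8L)$. For $z\in D$ we then have $d(z)/2<d<3d(z)/2$ in $Q_{\kappa d(z)}(z)$. For $z_0\in\p D$ and $r>0$ we define
\begin{align*}
\Psi_r(z_0)&=\{[x',h,t]\mid |x'-x_0'|<r,\ 0<h<r,\ |t-t_0|<r^2\},\\
\Delta_r(z_0)&=\{[x',0,t]\mid |x'-x_0'|<r,\ |t-t_0|<r^2\},\\
A_r^\pm(z_0)&=[x_0',\,r/2,\,t_0\pm3r^2/4].
\end{align*}
To \emph{vanish on} $\Delta_r(z_0)$ always means to do so continuously. Translations and parabolic dilations preserve \eqref{lip}, so in the proofs we often take $z_0=0$ and $r=1$. A function $f$ which satisfies \eqref{lip} on a subset extends to one satisfying it everywhere, so our results are local.

\section{Decay at the boundary and the Carleson estimate}\label{S:car}

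The arguments of this section are standard, see \cite{S} and \cite{FSY}. We include them in the form that we need. For $b\ge0$, let $\mathcal S(b)$ be the class of continuous functions which satisfy \eqref{pucci} with $B$ replaced by $b/d(z)$.

\begin{lemma}\label{L:chain}
Let $w\ge0$ belong to $\mathcal S(b)$ in $\Psi_r(z_0)$. There are $c,C$ and $M\ge1$, depending only on $n,p,L,b$, such that
\[
c\,(d/r)^Mw(A_r^-(z_0))\le w\le C\,(r/d)^Mw(A_r^+(z_0))\qquad\text{in }\Psi_{3r/4}(z_0).
\]
\end{lemma}

\begin{proof}
Take $z_0=0$, $r=1$. Suppose that $z_i=[x_i',h_i,t_i]\in\Psi_{7/8}$, $i=1,2$, satisfy
\[
h/K\le h_i\le Kh,\qquad|x_1'-x_2'|\le Kh,\qquad h^2/K\le t_2-t_1\le Kh^2.
\]
Join them by a segment in the coordinates $(x',h,t)$, and divide it into $N$ equal parts. Consecutive points differ in time by $\sigma^2=(t_2-t_1)/N$. If $N=N(K,L)$ is large, they differ in space by at most $4L\sigma$, and (I) applies to each pair with radius $5L\sigma$. Thus $w(z_1)\le Cw(z_2)$, with $C$ depending also on $K$.

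Given $[x',h,t]\in\Psi_{3/4}$, apply this along the points $[x',2^jh,t+(4^j-1)h^2/100]$ until $2^jh\ge1/4$, and once more to reach $A_1^+$. The number of steps is at most $C+\log_2(1/h)$, which gives the upper bound. The lower bound follows from the analogous chain backward in time.
\end{proof}

\begin{lemma}\label{L:decay}
There is a universal $\alpha\in(0,1)$ such that every bounded solution $u$ in $\Psi_r(z_0)$ which vanishes on $\Delta_r(z_0)$ satisfies
\[
|u|\le C(d/r)^\alpha\sup_{\Psi_r(z_0)}|u|\qquad\text{in }\Psi_{r/2}(z_0).
\]
\end{lemma}

\begin{proof}
For $z_1\in\Delta_{r/2}(z_0)$, the function $w=\max\{\pm u,0\}$, extended by zero outside $D$, is a subsolution in $Q_{\kappa r}(z_1)$. By iteration it suffices to find universal $K$ and $c$ such that
\[
\sup_{Q_\rho(z_1)}w\le(1-c)S,\qquad S=\sup_{Q_{K\rho}(z_1)}w,
\]
whenever $K\rho\le\kappa r$. Take $z_1=0$, $\rho=1$, and $y=-5Le_n$. By \eqref{dlip}, $w(x,-2)=0$ for $|x-y|\le1$. Let
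\[
V(x,t)=G_p(x-y,t+2+\ve)-\eta.
\]
First choose $\eta>0$ so that $V\ge\eta$ in $Q_1$ for all $\ve\in(0,1)$. Next choose $\ve$ so that $V(x,-2)\le0$ for $|x-y|\ge1$. Finally choose $K\ge 4$ so that $V\le0$ for $|x|\ge K/2$ and $t\ge-2$. With $V_0=G_p(0,\ve)$, we have $w\le S(1-V/V_0)$ on the parabolic boundary of $\{|x|<K/2\}\times(-2,1)$. By (III) and (IV), $w\le(1-\eta/V_0)S$ in $Q_1$.
\end{proof}

\begin{lemma}[Carleson estimate]\label{L:carleson}
If $u\ge0$ is a solution in $\Psi_r(z_0)$ which vanishes on $\Delta_r(z_0)$, then $u\le Cu(A_r^+(z_0))$ in $\Psi_{r/2}(z_0)$.
\end{lemma}

\begin{proof}
Take $z_0=0$, $r=1$, and let $M$ be as in Lemma \ref{L:chain} with $b=0$. Set
\[
\rho(z)=\tfrac34-\max\{|x'|,d(z),|t|^{1/2}\},\qquad N=\sup_{\Psi_{3/4}}\rho^Mu<\infty.
\]
Let $z\in\Psi_{3/4}$ and $0<\delta<1/8$. If $d(z)\ge\delta\rho(z)$, Lemma \ref{L:chain} gives $\rho(z)^Mu(z)\le C\delta^{-M}u(A_1^+)$. Otherwise, let $z_1$ be the foot of $z$. In $\Psi_{\rho(z)/4}(z_1)$ we have $\rho\ge\rho(z)/2$, so Lemma \ref{L:decay} gives $\rho(z)^Mu(z)\le C\delta^\alpha N$. Choosing $\delta$ with $C\delta^\alpha\le1/2$, we find $N\le Cu(A_1^+)$. Since $\rho\ge1/4$ in $\Psi_{1/2}$, the lemma follows.
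\end{proof}

\section{Monotone solutions and a Liouville theorem}\label{S:liou}

In this section we allow $n\ge1$. We fix $\theta\in(0,1]$, and constants depend only on $n,p,\theta$. For a unit vector $e$, consider the parabolic cone
\[
\C=\{(he+y,s)\mid h\ge0,\ |y|+|s|^{1/2}\le\theta h\}.
\]

\begin{dfn}
A function $u\in C(\R^{n+1})$ is \emph{monotone} (in the direction $e$) if $u(z+\zeta)\ge u(z)$ for all $z\in\R^{n+1}$ and $\zeta\in\C$. For such a function we set $\om_z(r)=u(z+re)-u(z)$.
\end{dfn}

The function $\om_z$ is nonnegative and nondecreasing. From the definition,
\begin{equation}\label{supom}
\sup_{Q_r(z)}u\le u(z)+\om_z(2r/\theta),
\end{equation}
and, wherever $u$ is differentiable in $x$,
\begin{equation}\label{cone}
\langle Du,e\rangle\ge\theta|Du|.
\end{equation}
The cone $\C$ contains translations in both directions of time. This removes the time lag from the Harnack inequality, as the next lemma shows.

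\begin{lemma}\label{L:doubling}
Let $u$ be monotone.
\begin{itemize}
\item[(i)] If $u$ is a solution in $Q_{6r}(z)\cap\operatorname{int}(z+\C)$, then $\om_z(2r)\le C\om_z(r)$.
\item[(ii)] If $u$ is a solution in $Q_{K_0r}(z)$, where $K_0=120/\theta^2$, then $\osc_{Q_r(z)}u\le C\om_z(r)$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $z=0$, $r=1$ and $u(0)=0$. Then $u\ge0$ in $\C$.

(i) By monotonicity, $u(2e,0)\le u(4e,-4\theta^2)$. The segment
\[
\{((1+3\sigma)e,-4\theta^2\sigma)\mid0\le\sigma\le1\}
\]
lies in the interior of $\C$, because $2\sqrt\sigma\le(1+3\sigma)/\sqrt3$. A Harnack chain along it gives $u(4e,-4\theta^2)\le Cu(e,0)$.

(ii) Let $S$ be the supremum of $u$ in $Q_{10/\theta}$. By \eqref{supom} and (i), $S\le\om_0(20/\theta^2)\le C\om_0(1)$. Let $z_-=(-4e/\theta,-1)$. The Harnack inequality for the nonnegative solution $S-u$ gives $S-u(z_-)\le CS$. Since $Q_1\subset z_-+\C$, we obtain $-CS\le u\le S$ in $Q_1$.
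\end{proof}

No growth condition is assumed in the following result.

\begin{thrm}\label{T:liou}
A monotone solution of \eqref{p} in $\R^{n+1}$ has the form $\langle q,x\rangle+c$.
\end{thrm}

\begin{proof}
We take $e=e_n$ and suppose that $u$ is not of this form. We first note that
\begin{equation}\label{super}
\lim_{r\to\infty}\frac{\om_z(r)}{r}=\infty\qquad\text{for every }z.
\end{equation}
Otherwise, Lemma \ref{L:doubling} would give $\osc_{Q_{r_j}(z)}u\le C'r_j$ along a sequence $r_j\to\infty$. By (II), $Du$ would then be constant and $u$ independent of $t$.

We now argue by induction on $n$. If $n=1$, then $u_x\ge0$ solves a heat equation. By monotonicity and the Harnack inequality for $u_x$,
\[
\om_0(r)\le u(r+r/\theta,-r^2)-u(-r/\theta,-r^2)\le Cr\,u_x(0,0),
\]
which contradicts \eqref{super}. Let then $n\ge2$, and assume the theorem in dimension $n-1$.

\smallskip

\emph{Step 1: rescaling at an extremal slope.} By \eqref{super} the set $\{Du\ne0\}$ is not empty, and by \eqref{cone} the number
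\[
\mu=\sup_{\{Du\ne0\}}\frac{u_1}{u_n}
\]
is finite. Here $u_i=\p u/\p x_i$. Choose $z_k=(x_k,t_k)$ with $Du(z_k)\ne0$ and $u_1(z_k)/u_n(z_k)\to\mu$. As $r\to0$, the quotient $\om_{z_k}(r)/r$ tends to $u_n(z_k)\le|Du(z_k)|$. By \eqref{super} there is thus $r_k>0$ such that $\om_{z_k}(r_k)=2r_k|Du(z_k)|$. The functions
\[
v^k(x,t)=\frac{u(x_k+r_kx,\,t_k+r_k^2t)-u(z_k)}{\om_{z_k}(r_k)}
\]
are monotone solutions, and they are locally uniformly bounded by Lemma \ref{L:doubling}. By (II) a subsequence converges, with its gradients, to a monotone solution $v$ in $\R^{n+1}$ such that
\begin{equation}\label{norm}
v(0,0)=0,\qquad v(e_n,0)=1,\qquad|Dv(0,0)|=\tfrac12.
\end{equation}
Let $\tau=\mu e_n-e_1$ and $w=\langle Dv,\tau\rangle$. By the choice of $\mu$ and $z_k$, we have $w\ge0$ everywhere and $w(0,0)=0$.

\smallskip

\emph{Step 2: $v$ is constant along a family of lines.} Suppose that $w(z)=0$ and $Dv(z)\ne0$ at some $z=(x,t)$. Near $z$ the function $v$ is smooth, and
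\[
w_t=a_{ij}(Dv)w_{ij}+\frac{\p a_{ij}}{\p q_l}(Dv)\,v_{ij}\,w_l.
\]
By the strong maximum principle, $w=0$ in $\{|y-x|<\rho,\ t-\rho^2<s\le t\}$ for some $\rho>0$. In particular $\p_\tau Dv=Dw=0$ near $x$ at time $t$. It follows that the closed set
\[
\{\sigma\in\R\mid Dv(z+\sigma\tau)=Dv(z)\}
\]
is also open, since at each of its points we again have $w=0$ and $Dv\neq0$. It is therefore all of $\R$, and $v$ is constant on the line $z+\R\tau$.

Applying this first at the origin, we find $\rho>0$ such that $w=0$ and $Dv\ne0$ on $\{|x|<2\rho\}\times\{0\}$. Applying it then at $(0,0)$ and at $(\rho e_n,0)$, we get
\begin{equation}\label{lines}
v(\sigma\tau,0)=0,\qquad v(\rho e_n+\sigma\tau,0)=v(\rho e_n,0)\qquad\text{for all }\sigma\in\R.
\end{equation}

\smallskip

\emph{Step 3: reduction of the dimension.} The monotone solutions $v(\cdot+\sigma\tau)$ are nondecreasing in $\sigma$, because $w\ge0$. By \eqref{lines} and Lemma \ref{L:doubling} they are locally bounded, uniformly in $\sigma$. As $\sigma\to\infty$ they converge to a monotone solution $V$ which is constant in the direction $\tau$ and satisfies
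\[
V\ge v,\qquad V(0,0)=v(0,0).
\]
Let $P$ be the orthogonal projection onto $\tau^\perp$. We have $0<|Pe_n|\le1$, since $\tau$ is not parallel to $e_n$. The restriction of $V$ to $\tau^\perp\times\R$ is therefore a solution in $n-1$ space variables which is monotone in the direction $Pe_n/|Pe_n|$, with the same $\theta$. By the induction hypothesis $V$ is an affine function of $x$.

Consequently, $V-v\ge0$ satisfies \eqref{pucci} with $B=0$. It vanishes at the origin, so by the Harnack inequality it vanishes for $t<0$, and by continuity for $t=0$. Thus $v(\cdot,0)$ is affine, and \eqref{norm} gives $1=v(e_n,0)\le|Dv(0,0)|=1/2$. This contradiction completes the proof.
\end{proof}

The Liouville theorem has the following quantitative consequence.

\begin{prop}\label{P:nondeg}
If $u$ is monotone and is a solution in $Q_{K_0r}(z)$, then
\[
|Du(z)|\ge c\,\frac{\om_z(r)}{r}.
\]
\end{prop}

\begin{proof}
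If not, after normalizing we find monotone functions $u^k$, which are solutions in $Q_{K_0}$, such that
\[
u^k(0,0)=0,\qquad u^k(e_n,0)=1,\qquad\ve_k=|Du^k(0,0)|\to0.
\]
By Lemma \ref{L:doubling}(i) there is $N\ge1$ such that $u^k(re_n,0)\ge cr^N$ for $0<r\le1$. Let $r_k=\max\{1/k,\ve_k^{1/(2N)}\}$ and
\[
v^k(x,t)=\frac{u^k(r_kx,r_k^2t)}{u^k(r_ke_n,0)}.
\]
Lemma \ref{L:doubling} gives $|v^k|\le C\rho^N$ in $Q_\rho$ for $1\le\rho\le1/r_k$. Moreover, $|Dv^k(0,0)|\le C\ve_kr_k^{-N}\to0$. By (II) a subsequence converges to a monotone solution $v$ in $\R^{n+1}$ with $v(0,0)=0$, $v(e_n,0)=1$ and $Dv(0,0)=0$. This contradicts Theorem \ref{T:liou}.
\end{proof}

\section{A special solution in $D$}\label{S:G}

From now on $e=e_n$ and $\theta=1/(2L)$. By \eqref{dlip},
\begin{equation}\label{dmon}
d(z+\zeta)\ge d(z)\qquad\text{for all }z\in\R^{n+1},\ \zeta\in\C.
\end{equation}
In particular, $\operatorname{int}(z+\C)\subset D$ for $z\in\overline D$.

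\begin{thrm}\label{T:G}
There is a monotone function $G$ which vanishes outside $D$ and is a positive $C^\infty$ solution of \eqref{p} in $D$. There are universal $M\ge1$ and $\alpha\in(0,1)$ such that, for all $z_0\in\p D$ and $r>0$,
\begin{equation}\label{Ggrowth}
c\Big(\frac dr\Big)^M\le\frac{G}{G(z_0+re_n)}\le C\Big(\frac dr\Big)^\alpha\qquad\text{in }\Psi_r(z_0).
\end{equation}
Furthermore,
\begin{equation}\label{Ggrad}
c\,\frac Gd\le G_n\le|DG|\le C\,\frac Gd,\qquad|D^2G|\le C\,\frac{G}{d^2}\qquad\text{in }D.
\end{equation}
\end{thrm}

\begin{proof}
We may assume that $0\in\p D$.

\smallskip

\emph{Step 1: a solution in a strip.} Fix $R>1$ and let
\[
\Theta_k=\{|x'|<k,\ |t|<k^2,\ 0<d<R\}.
\]
At each boundary point $z_1$ with $t_1<k^2$, the complement of $\Theta_k$ contains a tusk. Indeed, it contains $z_1-\C$ if $d(z_1)=0$, it contains $z_1+\C$ if $d(z_1)=R$, and in the other cases it contains a half-space. Let $0\le\chi_k(x',t)\le1$ be continuous and nondecreasing in $k$, with $\chi_k=0$ outside $\{|x'|<k,\ |t|<k^2\}$ and $\chi_k=1$ on $\{|x'|\le k/2,\ |t|\le k^2/4\}$. By (III) there is a solution $u^k$ in $\Theta_k$ with boundary values $\chi_kd/R$, and $0\le u^k\le u^{k+1}\le1$ in $\Theta_k$.

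The limit $U_R=\lim_k u^k$ is a solution in $\{0<d<R\}$. We extend it by $0$ where $d\le0$ and by $1$ where $d\ge R$. It is continuous on $\{d=0\}$ by Lemma \ref{L:decay}, and on $\{d=R\}$ because $u^k\le U_R\le1$. It is positive in $D$: by the Harnack inequality, a zero in the strip would force it to vanish in the strip at all earlier times.

We claim that $U_R$ is monotone. Let $\zeta\in\C$ and $\mathcal O=\{z\in\Theta_k\mid d(z+\zeta)<R\}$. By \eqref{dmon}, both $u^k$ and $U_R(\cdot+\zeta)$ are solutions in $\mathcal O$. At a point $z\in\p\mathcal O$ with $t<k^2$ there are two cases. If $d(z+\zeta)\ge R$, then $U_R(z+\zeta)=1$. If not, then $z\in\p\Theta_k$ and $d(z)<R$, so that $u^k(z)=0$. By (III), $u^k\le U_R(\cdot+\zeta)$ in $\mathcal O$, and the inequality is trivial in $\Theta_k\setminus\mathcal O$. Letting $k\to\infty$ proves the claim.

\smallskip

\emph{Step 2: the limit $R\to\infty$.} By \eqref{supom} and Lemma \ref{L:doubling}(i) at $z=0$, the functions $U_R/U_R(e_n,0)$ are bounded on each compact set, uniformly for large $R$. They are locally equicontinuous by (II) and Lemma \ref{L:decay}. A subsequence converges locally uniformly to a monotone function $G$. It vanishes outside $D$, is a solution in $D$, and satisfies $G(e_n,0)=1$. By Lemma \ref{L:doubling}(i),
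\begin{equation}\label{Gdoub}
\om_z(h)\ge c\,(h/H)^M\om_z(H)\qquad\text{for }z\in\overline D,\ 0<h\le H,
\end{equation}
where $\om$ now refers to $G$. If $z\in\p D$, then $\om_z(H)\ge G(e_n,0)$ for large $H$. Hence $G>0$ in $D$.

\smallskip

\emph{Step 3: proof of \eqref{Ggrowth}.} Since $\Psi_{2r}(z_0)\subset Q_{Cr}(z_0)$, from \eqref{supom} and \eqref{Gdoub} we get $G\le CG(z_0+re_n)$ in $\Psi_{2r}(z_0)$. The upper bound now follows from Lemma \ref{L:decay}. Next, let $z\in\Psi_r(z_0)$ have foot $z_1$. For a universal $K\ge1$ the point $z_1+Kre_n$ belongs to $z_0+re_n+\C$. Thus \eqref{Gdoub} gives
\[
G(z)=\om_{z_1}(d(z))\ge c\,(d(z)/r)^M\om_{z_1}(Kr)\ge c\,(d(z)/r)^MG(z_0+re_n).
\]

\smallskip

\emph{Step 4: proof of \eqref{Ggrad}.} Let $z\in D$ have foot $z_1$, and let $h=d(z)$. By \eqref{Ggrowth} in $\Psi_{2h}(z_1)$,
\begin{equation}\label{Gwhit}
cG(z)\le G\le CG(z)\qquad\text{in }Q_{\kappa h}(z).
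\end{equation}
Then (II) gives $|DG(z)|\le CG(z)/h$. By \eqref{Ggrowth} in $\Psi_{Kh}(z_1)$, with $K$ universal and large,
\[
G(z+Khe_n)\ge G(z_1+Khe_n)\ge2G(z).
\]
Hence $\om_z(Kh)\ge G(z)$, and \eqref{Gdoub} gives $\om_z(\kappa h/K_0)\ge cG(z)$. From \eqref{cone} and Proposition \ref{P:nondeg} we conclude that $G_n(z)\ge\theta|DG(z)|\ge cG(z)/h$.

It follows that $|DG|$ is comparable to $G(z)/h$ throughout $Q_{\kappa h}(z)$. By (II), after rescaling to unit size, the coefficients $a(DG)$ have a universal H\"older bound in $Q_{\kappa h/2}(z)$. Schauder theory gives the smoothness of $G$ and the bound for $D^2G$.
\end{proof}

With \eqref{Ggrad} at hand we can subtract multiples of $G$ from an arbitrary solution. Nothing is assumed about the critical set of the latter.

\begin{lemma}\label{L:diff}
There is a universal $b$ such that, if $u$ is a solution in an open subset of $D$ and $m\in\R$, then $u-mG\in\mathcal S(b)$.
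\end{lemma}

\begin{proof}
Suppose that $u-mG-\phi$ has a local maximum at a point. There, for some $a\in\A(D\phi+mDG)$,
\[
\phi_t\le\tr(aD^2\phi)+m\tr\big((a-a(DG))D^2G\big).
\]
By \eqref{lipa} and \eqref{Ggrad}, the last term is at most $C|D\phi|\,|D^2G|/|DG|\le b|D\phi|/d$. This is one of the two inequalities in \eqref{pucci}. The other follows on replacing $u,m$ by $-u,-m$.
\end{proof}

We increase $M$, if necessary, so that both \eqref{Ggrowth} and Lemma \ref{L:chain}, with this value of $b$, hold with the same exponent.

\section{The boundary Harnack principle}\label{S:bhp}

The following is the main result of the paper.

\begin{thrm}\label{T:main}
Let $n\ge2$, $1<p<\infty$, and let $D$ be given by \eqref{D}, \eqref{lip}. There are $c,C>0$ and $\beta\in(0,1)$, depending only on $n,p,L$, with the following property. Let $z_0\in\p D$, $r>0$ and $A^\pm=A_r^\pm(z_0)$. If $u,v$ are positive solutions of \eqref{p} in $\Psi_r(z_0)$ which vanish on $\Delta_r(z_0)$, then for all $z,z'\in\Psi_{r/16}(z_0)$
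\begin{equation}\label{bhp}
c\,\frac{u(A^-)}{v(A^+)}\le\frac{u(z)}{v(z)}\le C\,\frac{u(A^+)}{v(A^-)},
\end{equation}
and
\begin{equation}\label{bhph}
\Big|\frac{u(z)}{v(z)}-\frac{u(z')}{v(z')}\Big|\le C\,\frac{u(A^+)\,v(A^+)}{v(A^-)^2}\Big(\frac{\|z-z'\|}{r}\Big)^\beta .
\end{equation}
\end{thrm}

The proof requires two barriers. Assume that $0\in\p D$ and $G(e_n,0)=1$, so that
\begin{equation}\label{Gunit}
cd^M\le G\le Cd^\alpha\qquad\text{in }\Psi_1.
\end{equation}
Fix a smooth function $0\le\chi(x',t)\le1$, equal to $0$ on $\{|x'|\le1/4,\ |t|\le1/16\}$ and to $1$ outside $\{|x'|<1/2,\ |t|<1/4\}$. Set
\[
\gamma=\frac1{2M},\qquad s=\frac M\alpha\,\chi,\qquad\sigma=\Big(1-\frac\alpha M\Big)\chi,
\]
and define
\[
W^-=G^{1+s}(1+G^\gamma),\qquad W^+=G^{1-\sigma}(1-G^\gamma).
\]
Where $\chi=0$, both functions behave like $G$ near $\p D$. Where $\chi=1$, they will lie on the two sides of the rough bounds from Section \ref{S:car}.

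\begin{lemma}\label{L:barrier}
There is a universal $\delta\in(0,1/4)$ such that the following holds in $\Sigma=\Psi_{1/2}\cap\{d<\delta\}$. We have $G^\gamma\le1/2$. For every $m\in\R$ and $k>0$, the function $V=mG+kW^-$ satisfies
\[
V_t<\tr(aD^2V)\qquad\text{for all }a\in\A(DV),
\]
and the function $V=mG+kW^+$ satisfies the opposite strict inequality.
\end{lemma}

\begin{proof}
Dividing by $k$, we may assume that $k=1$. Consider first $V=mG+\Phi(G,x,t)$, where $\Phi=\Phi(g,x,t)$ is any smooth function. With $\ell=m+\Phi_g$ we have
\begin{align*}
DV&=\ell DG+D_x\Phi,\qquad V_t=\ell G_t+\Phi_t,\\
D^2V&=\ell D^2G+\Phi_{gg}DG\otimes DG+DG\otimes D_x\Phi_g+D_x\Phi_g\otimes DG+D_x^2\Phi.
\end{align*}
Let $a\in\A(DV)$. By the equation for $G$, \eqref{lipa} and \eqref{Ggrad},
\[
\big|\ell\,(\tr(aD^2G)-G_t)\big|=\big|\ell\tr((a-a(DG))D^2G)\big|\le C\,\frac{|D_x\Phi|}{d}.
\]
Therefore
\begin{equation}\label{comp}
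\tr(aD^2V)-V_t=\Phi_{gg}\langle aDG,DG\rangle+E,
\end{equation}
where $\langle aDG,DG\rangle\ge cG^2/d^2$ and
\[
|E|\le C\Big(\frac{|D_x\Phi|+G|D_x\Phi_g|}{d}+|D_x^2\Phi|+|\Phi_t|\Big).
\]
Neither of these bounds depends on $m$.

By \eqref{Gunit}, for $\delta$ small we can make $G$ as small as we wish in $\Sigma$, and there we have
\begin{equation}\label{logs}
G^\gamma\ge cd^{1/2},\qquad1\le|\log G|\le C|\log d|.
\end{equation}
For $\Phi=g^{1+s}+g^{1+s+\gamma}$ we have $\Phi_{gg}\ge\gamma g^{s+\gamma-1}$ and $|E|\le CG^{1+s}(\log G)^2/d$. By \eqref{comp} and \eqref{logs},
\[
\tr(aD^2V)-V_t\ge\frac{G^{1+s}}{d^2}\big(cd^{1/2}-Cd(\log d)^2\big),
\]
which is positive if $\delta$ is small.

For $\Phi=g^{1-\sigma}-g^{1-\sigma+\gamma}$ we have
\[
g^{1+\sigma}\Phi_{gg}=-\sigma(1-\sigma)-(\gamma-\sigma)(1-\sigma+\gamma)g^\gamma.
\]
Recall that $1-\sigma\ge\alpha/M$. If $\sigma\le\gamma/2$, the right-hand side is at most $-\frac{\alpha\gamma}{2M}g^\gamma$. If $\sigma\ge\gamma/2$, it is at most $-\frac{\alpha\gamma}{2M}+2g^\gamma$. In both cases it is at most $-cg^\gamma$ when $g$ is small. Since $|E|\le CG^{1-\sigma}(\log G)^2/d$, we obtain
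\[
\tr(aD^2V)-V_t\le-\frac{G^{1-\sigma}}{d^2}\big(cd^{1/2}-Cd(\log d)^2\big)<0
\]
for $\delta$ small.
\end{proof}

\begin{lemma}\label{L:two}
Let $u$ be a solution in $\Psi_r(z_0)$, of arbitrary sign, which vanishes on $\Delta_r(z_0)$. Let $q=u/G$.
\begin{itemize}
\item[(i)] If $q\ge m$ in $\Psi_r(z_0)$ for some $m\in\R$, then
\[
q-m\ge c\,\big(q(A_r^-(z_0))-m\big)\qquad\text{in }\Psi_{r/4}(z_0).
\]
\item[(ii)] If $|u|\le S$ in $\Psi_r(z_0)$, then $|q|\le CS/G(z_0+re_n)$ in $\Psi_{r/4}(z_0)$.
\end{itemize}
\end{lemma}

\begin{proof}
The estimates of Theorem \ref{T:G} are invariant under dilations and under multiplication of $G$ by a positive constant. We may thus assume that $z_0=0$, $r=1$ and $G(e_n,0)=1$. At each point of $\p\Sigma$ we have $d=0$, or $d=\delta$, or $\chi=1$.

(i) Let $w=u-mG\ge0$ and $k=w(A_1^-)$. We may assume that $k>0$. By Lemmas \ref{L:diff} and \ref{L:chain},
\begin{equation}\label{wlow}
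w\ge ckd^M\qquad\text{in }\Psi_{3/4}.
\end{equation}
At the points of $\p\Sigma$ where $\chi=1$ we have $W^-\le2G^{M/\alpha}\le Cd^M$. Where $d=\delta$ we have $W^-\le 2$, and where $d=0$ both $w$ and $W^-$ vanish. Hence, for a universal $c_1>0$,
\begin{equation}\label{lowcomp}
u\ge mG+c_1kW^-
\end{equation}
on $\p\Sigma$. By Lemma \ref{L:barrier} and Definition \ref{D:sol}, the difference of the two sides has no local minimum in $\Sigma$. So \eqref{lowcomp} holds in $\Sigma$. In $\Sigma\cap\Psi_{1/4}$ we have $W^-\ge G$, and therefore $w\ge c_1kG$. In the rest of $\Psi_{1/4}$, the bound $w\ge ckG$ follows from \eqref{wlow} and \eqref{Gunit}. Since $k=(q(A_1^-)-m)G(A_1^-)$ and $G(A_1^-)\ge c$, we obtain (i).

(ii) By Lemma \ref{L:decay}, $|u|\le CSd^\alpha$ on $\overline\Sigma$. At the points of $\p\Sigma$ where $\chi=1$ we have $W^+\ge\frac12G^{\alpha/M}\ge cd^\alpha$. Where $d=\delta$ we have $W^+\ge G/2\ge c$. Hence $\pm u\le C_1SW^+$ on $\p\Sigma$, and by Lemma \ref{L:barrier} also in $\Sigma$. Finally, $W^+\le G$ in $\Sigma\cap\Psi_{1/4}$, while $G\ge c$ in the rest of $\Psi_{1/4}$.
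\end{proof}

Since part (i) holds for every $m$, it can be iterated.

\begin{thrm}\label{T:quot}
Let $u$ be a solution in $\Psi_r(z_0)$ which vanishes on $\Delta_r(z_0)$, and let $|u|\le S$. Then $q=u/G$ satisfies, for a universal $\beta\in(0,1)$,
\[
|q(z)-q(z')|\le\frac{CS}{G(z_0+re_n)}\Big(\frac{\|z-z'\|}{r}\Big)^\beta,\qquad z,z'\in\Psi_{r/8}(z_0).
\]
\end{thrm}

\begin{proof}
We normalize as before, and take $S=1$. By Lemma \ref{L:two}(ii), $|q|\le C$ in $\Psi_{1/4}$. Let $z_1\in\Delta_{1/8}$ and $\rho\le1/8$, so that $\Psi_\rho(z_1)\subset\Psi_{1/4}$. Let $m_-$ and $m_+$ be the infimum and the supremum of $q$ in $\Psi_\rho(z_1)$. Lemma \ref{L:two}(i), applied to $u$ and to $-u$, gives in $\Psi_{\rho/4}(z_1)$
\[
q-m_-\ge c\,\big(q(A^-_\rho(z_1))-m_-\big),\qquad m_+-q\ge c\,\big(m_+-q(A^-_\rho(z_1))\big).
\]
The oscillation of $q$ in $\Psi_{\rho/4}(z_1)$ is therefore at most $(1-c)(m_+-m_-)$. By iteration there is a universal $\beta>0$ such that
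\begin{equation}\label{oscq}
\osc_{\Psi_\rho(z_1)\cap\Psi_{1/4}}q\le C\rho^\beta\qquad\text{for all }\rho>0.
\end{equation}
We may assume that $\beta\le\beta_0$, where $\beta_0$ is the exponent in \eqref{holder} corresponding to $Br\le b$.

Now let $z,z'\in\Psi_{1/8}$, let $z_1$ be the foot of $z$, and let $h=d(z)$. If $z'\notin Q_{\kappa h/2}(z)$, then both points lie in $\Psi_\rho(z_1)$ with $\rho=20L\|z-z'\|$, and \eqref{oscq} gives the conclusion. Suppose instead that $z'\in Q_{\kappa h/2}(z)$, and let $w=u-q(z)G$. By \eqref{oscq} and \eqref{Gwhit}, $|w|\le Ch^\beta G(z)$ in $Q_{\kappa h}(z)$. Since $w(z)=0$, Lemma \ref{L:diff} and \eqref{holder} yield
\[
|q(z')-q(z)|=\frac{|w(z')|}{G(z')}\le Ch^\beta\Big(\frac{\|z-z'\|}{h}\Big)^{\beta_0}\le C\|z-z'\|^\beta. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Take $z_0=0$, $r=1$ and $G(e_n,0)=1$. By Lemma \ref{L:carleson}, $u\le Cu(A^+)$ in $\Psi_{1/2}$. We apply Lemma \ref{L:two}(ii) and Theorem \ref{T:quot} in $\Psi_{1/2}$, and Lemma \ref{L:two}(i) with $m=0$ in $\Psi_1$. For $z,z'\in\Psi_{1/16}$ we obtain
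\begin{equation}\label{uG}
c\,u(A^-)\le\frac uG(z)\le Cu(A^+),\qquad\Big|\frac uG(z)-\frac uG(z')\Big|\le Cu(A^+)\|z-z'\|^\beta.
\end{equation}
The same estimates hold for $v$, and they imply in particular that $v(A^-)\le Cv(A^+)$. Writing $u/v=(u/G)/(v/G)$ gives \eqref{bhp} and \eqref{bhph}.
\end{proof}

\section{Gradient bounds and the backward Harnack inequality}\label{S:app}

Close to the boundary, every positive solution inherits the properties of $G$.

\begin{thrm}\label{T:grad}
Let $u$ be as in Theorem \ref{T:main}, and let $H=u(A^+)/u(A^-)$. There is a universal $c_0>0$ such that, with $r_*=c_0H^{-1/\beta}r$, the function $u$ is $C^\infty$ in $\Psi_{r_*}(z_0)$ and
\[
c\,\frac ud\le u_n\le|Du|\le C\,\frac ud\qquad\text{in }\Psi_{r_*}(z_0).
\]
Moreover, $u(A_\rho^+(z_0))\le Cu(A_\rho^-(z_0))$ for $0<\rho\le r_*$.
\end{thrm}

\begin{proof}
We normalize as above, and let $q=u/G$. Since $H\ge c$, we have $2r_*\le1/16$ when $c_0$ is small. By \eqref{uG},
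\[
|q(z')-q(z)|\le\ve\,q(z)\qquad\text{for }z,z'\in\Psi_{2r_*},
\]
where $\ve=Cc_0^\beta$. We take $c_0$ so small that $\ve\le1/2$. The last assertion then follows from \eqref{Ggrowth}.

Let $z\in\Psi_{r_*}$, $h=d(z)$ and $w=u-q(z)G$. By \eqref{Gwhit}, in $Q_{\kappa h}(z)$ we have $|w|\le C\ve u(z)$, and both $u$ and $q(z)G$ are at most $Cu(z)$. Applying (II) to these two solutions, we see that the $\alpha_0$-H\"older seminorm of $Dw$ in $Q_{\kappa h/2}(z)$ is at most $Cu(z)h^{-1-\alpha_0}$. Taylor's formula with increment $\eta h$, where $0<\eta<\kappa/2$, gives
\[
|Dw(z)|\le C\Big(\frac\ve\eta+\eta^{\alpha_0}\Big)\frac{u(z)}{h}.
\]
On the other hand, \eqref{Ggrad} gives $cu(z)/h\le q(z)G_n(z)\le q(z)|DG(z)|\le Cu(z)/h$. Choosing first $\eta$ and then $c_0$ small, we obtain the gradient bounds. Smoothness follows from (II).
\end{proof}

For solutions which vanish on the whole lateral boundary of a cylinder, the time lag disappears from the estimates.

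\begin{cor}\label{C:cyl}
Let $\Omega\subset\Rn$ be a bounded Lipschitz domain, $x_0\in\Omega$, and $0<2\delta<T$. Let $u,v$ be positive solutions of \eqref{p} in $\Omega\times(0,T)$ which vanish on $\p\Omega\times(0,T)$, with $u(x_0,T/2)=v(x_0,T/2)$. Then $u/v$ extends continuously to $\overline\Omega\times[\delta,T-\delta]$, where it satisfies
\[
C^{-1}\le\frac uv\le C,\qquad\Big|\frac uv(z)-\frac uv(z')\Big|\le C\|z-z'\|^\beta.
\]
Here $C$ and $\beta>0$ depend only on $n,p,\Omega,x_0,\delta,T$.
\end{cor}

\begin{proof}
Lemma \ref{L:carleson} and the Harnack inequality give $u(\cdot,\delta/8)\le Cu(x_0,\delta/4)$ in $\Omega$. By comparison with a constant, the same bound holds at all later times. For each compact $K\subset\Omega$, the Harnack inequality also gives $u\ge c_Ku(x_0,\delta/4)$ on $K\times[\delta/2,T-\delta/2]$. All the values of $u$ on this set are thus comparable to $u(x_0,T/2)$, and the same is true for $v$. It remains to cover $\p\Omega\times[\delta,T-\delta]$ by finitely many small boxes, to apply Theorem \ref{T:main} in each of them after a rotation, and to use \eqref{holder} in the interior.
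\end{proof}

\begin{rmrk}
The graph structure of $\p D$ enters in an essential way through \eqref{dmon}. Our method does not decide whether \eqref{bhp} holds in non-tangentially accessible domains which are not locally graphs.
\end{rmrk}

\end{document}
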